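\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\m athfrak{p}}
\renewcommand{\fp}{\mathfrak{p}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\begin{document}

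\title[Uniform boundedness over split prime $\BZ_p$-extensions]{Uniform boundedness of torsion of elliptic curves over the split prime $\BZ_p$-extension of an imaginary quadratic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an imaginary quadratic field, let $p=\fp\overline{\fp}$ be a prime that splits in $K$, and let $K_\infty$ be the $\BZ_p$-extension of $K$ unramified outside $\fp$. We prove that the torsion subgroups of all elliptic curves defined over $K_\infty$ have bounded order, apart from the $p$-primary torsion of curves with complex multiplication by $K$, which can be infinite. In particular, only finitely many primes occur as the order of a torsion point. The main step is local. A point of $X_0(N)$ which is $\fp$-adically near the cusp $\infty$, and which is first defined over a high layer of $K_\infty$, has a nonzero component at every newform of level $N$ and every faithful character of that layer. A single nonzero twisted $L$-value therefore excludes such a point, and we find one for all large primes $N$ and all high layers.
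\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
By the theorems of Mazur \cite{mazur77}, Kamienny \cite{kamienny} and Merel \cite{merel96}, the torsion of an elliptic curve over a number field is bounded in terms of the degree of the field; another proof was recently given by Yap \cite{yap}. Such a bound says nothing about an infinite extension. On the other hand, since \cite{mazur72} one expects many $\BZ_p$-extensions to share the diophantine finiteness properties of number fields. This leads to the first question studied here.

\begin{ques}\label{q1}
Let $F$ be a $\BZ_p$-extension of a number field. Are there only finitely many primes $N$ such that some elliptic curve defined over $F$ has an $F$-rational point of order $N$?
\end{ques}

The earlier results known to us concern curves defined over a fixed number field. Imai \cite{imai} and Ribet \cite{ribet81} proved that such a curve has finite torsion over cyclotomic towers. Chou, Daniels, Krijan and Najman \cite{CDKN} classified the torsion of curves $E/\BQ$ over the $\BZ_p$-extensions of $\BQ$. Recently Li \cite{li} and Xu and Yuan \cite{XY} studied the torsion of curves $E/\BQ$ over the $\BZ_p$-extensions of quadratic fields. In Question \ref{q1}, the $j$-invariant may lie in an arbitrarily high layer.

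One can also ask for the full analogue of Merel's theorem.

\begin{ques}\label{q2}
Is the order of $E(F)_\tor$ bounded as $E$ runs over the elliptic curves defined over $F$?
\end{ques}

We answer both questions for the split prime $\BZ_p$-extension of an imaginary quadratic field, which underlies the work of Coates and Wiles \cite{CW}. For this tower, Kwon and Sun \cite{KS} and Xu \cite{xu} proved the non-vanishing of almost all twisted $L$-values of a fixed cusp form, and \cite{xu} applies this to the finite generation of Mordell--Weil groups. Results of that kind treat one modular curve at a time. They hold above a layer which depends on the curve, and so they do not bound $N$.

\subsection{Main Results}
Let $K$ be an imaginary quadratic field, and let $p$ be a prime with $p\CO_K=\fp\overline{\fp}$ and $\fp\neq\overline{\fp}$. The case $p=2$ is allowed, and the class number of $K$ is arbitrary. Let $K_\infty$ be the unique $\BZ_p$-extension of $K$ unramified outside $\fp$, and let $K_n$ be its layer of degree $p^n$. We fix a finite abelian extension $F_0/K$ such that
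\begin{enumerate}
\item[(a)] $[F_0:K]$ is prime to $p$;
\item[(b)] if $p$ is odd, the ramification index of $\fp$ in $F_0$ is less than $p-1$.
\end{enumerate}
Put
\[F_n=F_0K_n,\qquad F=F_0K_\infty.\]
The choice $F_0=K$ is always permitted, and gives $F=K_\infty$. If $p$ is odd and prime to the class number of $K$, one may also take for $F$ the full ray class field $K(\fp^\infty)$.

\begin{thm}\label{main}
For each integer $d\geq1$ there is a constant $B$, depending only on $F$ and $d$, with the following property. Let $L/F$ be an extension of degree at most $d$, and let $E/L$ be an elliptic curve with $j(E)\in F$. Then:
\begin{enumerate}
\item[(i)] The prime-to-$p$ part of $E(L)_\tor$ has order at most $B$.
\item[(ii)] If $E$ does not have complex multiplication by an order of $K$, then $E(L)_\tor$ has order at most $B$.
\end{enumerate}
\end{thm}

The case $L=F=K_\infty$ answers Questions \ref{q1} and \ref{q2}. The exception in (ii) is necessary, as we show in Appendix B. Our bound for the primes dividing $\#E(L)_\tor$ is effective. The constant $B$ is not, since the treatment of prime powers uses Faltings' theorem. We do not treat $j$-invariants in arbitrary finite extensions of $F$, nor the $\BZ_p$-extensions of $K$ that are ramified at both primes above $p$.

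The bound for the primes comes from the following descent theorem. Its point is that $n_0$ does not depend on $N$.

\begin{thm}\label{descent}
There are effective constants $n_0$ and $N_0$, depending only on $F$, such that the following holds for every prime $N>N_0$. If $x\in X_0(N)(F)$ specializes to the cusp $\infty$ at every place above $\fp$, then $x\in X_0(N)(F_{n_0})$.
\end{thm}

\subsection{Idea for the Proofs}
The proof combines three tools:
\begin{itemize}
\item $p$-adic logarithms of points near a cusp, as in Mazur's formal immersion argument \cite{mazur78} and the method of Chabauty and Coleman \cite{coleman};
\item the Euler system of Beilinson--Flach elements, due to Bertolini, Darmon and Rotger \cite{BDR} and to Kings, Loeffler and Zerbes \cite{KLZ};
\item first moments of central $L$-values, over characters as in \cite{rohrlich, LR, KS}, and over newforms as in \cite{duke}.
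\end{itemize}
Twisted $L$-values were combined with formal immersions by Merel \cite{merel01} and by Ellenberg \cite{ellenberg}, for particular number fields.

The direct approach would be to find a quotient $A_f$ of $J_0(N)$ whose rank does not grow in the tower. This requires all the twists of $f$ by characters of a given layer to have nonzero central value. The usual passage from one character to all of them is by Galois conjugation. It is not available uniformly in $N$, because we cannot exclude that the Hecke field of $f$ contains a large part of $\BQ(\mu_{p^\infty})$.

We show that one nonzero value is enough. Let $x$ be as in Theorem \ref{descent}, first defined over $F_n$, and let $\sigma$ generate $\Gal(F_n/F_{n-1})$. If $z$ is the Tate parameter of $x$, then the logarithm of $\sigma x-x$ with respect to $f$ is
\[\sum_{m\geq1}a_m(f)\,\delta_m,\qquad \delta_m=\frac{\sigma z^m-z^m}{m}.\]
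Wild ramification makes $\delta_m$ strictly smaller than $\delta_1$ for every $m\geq2$, in spite of the denominators. The elements of trace zero over $F_{n-1}$ break up into lines over a cyclotomic field, and on a suitable line the strict inequality survives specialization at every faithful character. As $a_1(f)=1$, none of these specializations vanishes, whatever $f$ is. By the Euler system, all the corresponding $L$-values are zero. We then show that their average over the forms and the characters is close to $1$, with no restriction on the relative sizes of $N$ and $p^n$.

\subsection{Layout of the Paper}
Section \ref{sec2} fixes notation and collects the properties of the tower. Section \ref{sec3} contains the non-vanishing theorems. In Section \ref{sec4} we study logarithms under specialization and prove Theorem \ref{descent}. Theorem \ref{main} is proved in Section \ref{sec5}. Appendix A checks the hypotheses of the Euler system theorem, and Appendix B gives a curve with infinite torsion over $K_\infty$.

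\section{Notation and Preliminaries}\label{sec2}

\subsection{General Setting}
We fix embeddings of $\Qb$ into $\BC$ and $\Qb_p$, and normalize the $p$-adic valuation by $v(p)=1$. The absolute Galois group of a field $L$ is $G_L$. We write $\epsilon_K$ for the quadratic character of $K$, and $\Nm\fb$ for the norm of an ideal of $K$. Implied constants may depend on $F$ and on a small number $\eps>0$.

A \emph{newform} is always normalized, of weight $2$ and of trivial character. We write
\[f=\sum_{m\geq1}a_m(f)t^m,\qquad t=e^{2\pi i\tau},\qquad \lambda_f(m)=a_m(f)m^{-1/2},\]
and let $A_f/\BQ$ be the associated abelian variety. Let $\theta$ be a character of $\Gal(L/K)$, where $L/K$ is finite and abelian. We denote by $(A_f(L)\otimes\Qb)^{f,\theta}$ the subspace on which the Hecke operators act through $f$ and the Galois group acts through $\theta$.

Let $L(f/K,\theta,s)$ be the $L$-function of the base change of $f$ to $K$ twisted by $\theta$, with centre $s=1$. It is the Rankin--Selberg convolution of $f$ with the weight one theta series of $\theta$. By Shimura \cite{shimura}, the vanishing of $L(f/K,\theta,1)$ is unchanged when an automorphism of $\Qb$ is applied to the pair $(f,\theta)$. Since $f$ has real coefficients, it is also unchanged when $\theta$ is replaced by $\theta^{-1}$.

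The following theorem is deduced from \cite{KLZ} in Appendix A.

\begin{thm}\label{rank0}
Let $f$ be a newform without complex multiplication. Suppose that $\theta$ is at most tamely ramified at $\overline{\fp}$, and that its restriction to the wild inertia group at $\fp$ has order at least $3$. If $L(f/K,\theta,1)\neq0$, then $(A_f(L)\otimes\Qb)^{f,\theta}=0$.
\end{thm}

\subsection{The Split Prime Tower}
Put
\[\Gamma=\Gal(K_\infty/K),\quad \Gamma_n=\Gal(K_n/K),\quad \Delta=\Gal(F_0/K).\]
By (a), the group $G_n=\Gal(F_n/K)$ is $\Delta\times\Gamma_n$. We identify $K_\fp$ with $\BQ_p$, and let $r:\BZ_p^\times\to\Delta\times\Gamma$ be the local reciprocity map. Let $\mu$ be the torsion subgroup of $\BZ_p^\times$.

The inertia group of $\fp$ in $\Gamma$ is open, say equal to $\Gamma^{p^a}$. Thus $F/F_a$ is totally ramified at the places above $\fp$, and $F$ has finite residue fields there. For $n>a$, define
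\[q=q_n=\begin{cases}p^{n-a+1}&\text{if $p$ is odd,}\\ 2^{n-a+2}&\text{if $p=2$.}\end{cases}\]
The kernel of $\BZ_p^\times\to\Gamma_n$ is $\mu(1+q\BZ_p)$. Hence every faithful character of $\Gamma_n$ has as conductor the power $\fp^c$ of norm $q$. The kernel of $\BZ_p^\times\to G_n$ is
\begin{equation}\label{kernel}
W(1+q\BZ_p),\qquad W=\ker(\mu\to\Delta).
\end{equation}
We have $\#W\geq2$. For odd $p$ this is (b), and for $p=2$ it follows from (a).

Fix an integer $s\geq1$. Let $\CK_n$ be the set of integral ideals of $K$, prime to $\fp$, whose Artin symbol in $\Gamma_n$ is killed by $p^s$.

\begin{lem}\label{count}
There is $\delta>0$ such that the following hold for all $n>a$, with $\delta$ and the implied constants depending on $s$.
\begin{enumerate}
\item[(1)] The number of $\fb\in\CK_n$ with $\Nm\fb\leq X$ is $O(1+X/q)$.
\item[(2)] Every $\fb\in\CK_n$ other than $\CO_K$ has $\Nm\fb\gg q^\delta$.
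\item[(3)] For $g\in\Gamma_n$, there are $O(1)$ classes $u\in(\BZ/q\BZ)^\times$ such that $g\,r(u)$ is killed by $p^s$ in $\Gamma_n$. In particular, the integers $k$ with $(k)\in\CK_n$ lie in $O(1)$ classes modulo $q$.
\end{enumerate}
\end{lem}

\begin{proof}
The ray class group modulo $\fp^c$ has order $O(q)$ and maps onto $\Gamma_n$. So $\CK_n$ is the union of the classes in a subgroup of order $e=O(1)$.

Let $\fb_0$ be an ideal in one of these classes. Any integral ideal in the same class is $\alpha\fb_0$ with $\alpha\in1+\fp^c\fb_0^{-1}$. Distinct such $\alpha$ are at distance at least $(q/\Nm\fb_0)^{1/2}$ in $\BC$, and we count those with $|\alpha|\leq(X/\Nm\fb_0)^{1/2}$. This gives (1).

In (2), we have $\fb^e=(\alpha)$ with $\alpha\equiv1\bmod\fp^c$ and $\alpha\neq1$. Hence $|\alpha-1|^2\geq q$ and $\Nm\fb^e\gg q$.

The kernel of $(\BZ/q\BZ)^\times\to\Gamma_n$ has order at most $\#\mu$, and the Artin symbol of $(k)$ is $r(k)^{-1}$. This gives (3).
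\end{proof}

\subsection{A Ramification Estimate}
For $n>a$, let $\sigma$ be a generator of $\Gal(F_n/F_{n-1})$. It has order $p$, and lies in the inertia group of every place $w$ of $F_n$ above $\fp$.

\begin{lem}\label{ram}
For every integer $z$ of $F_{n,w}$, we have $v(\sigma z-z)>1/(p-1)$.
\end{lem}

\begin{proof}
Let $\zeta$ be a primitive $q$-th root of unity. By \eqref{kernel} and local class field theory, $F_{n,w}\BQ_p^{\rm ur}$ is the subfield of $\BQ_p^{\rm ur}(\zeta)$ fixed by $W$. Its ring of integers is generated over that of $\BQ_p^{\rm ur}$ by the uniformizer
\[\varpi=\prod_{b\in W}(1-\zeta^b).\]
So it is enough to treat $z=\varpi$. The element $\sigma$ is induced by $\zeta\mapsto\zeta\xi$, for some $\xi$ of order $p$. We have
\[\frac{1-(\zeta\xi)^b}{1-\zeta^b}=1+\zeta^b\,\frac{1-\xi^b}{1-\zeta^b},\]
and the last term has valuation $1/(p-1)-v(1-\zeta)>0$. Taking the product over $b$, we find
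\[v(\sigma\varpi-\varpi)\geq\frac1{p-1}+(\#W-1)\,v(1-\zeta)>\frac1{p-1}.\qedhere\]
\end{proof}

\section{Non-Vanishing of Twisted $L$-Values}\label{sec3}

In this section, $\psi$ is a character of $\Delta$, and $\chi$ is a faithful character of $\Gamma_n$ with $n>a$. We first set up the average over $\chi$. We then apply it to a fixed newform, and to the family of all newforms of prime level.

\subsection{Root Numbers}
Let $f$ be a newform without complex multiplication, and let $\pi$ be the twist by $\psi$ of its base change to $K$. It is a cuspidal representation of $\mathrm{GL}_2$ over $K$. We call $n$ \emph{admissible} if, for all faithful $\chi$, the representation $\pi_\fp\otimes\chi_\fp$ has the same $L$-factor and $\epsilon$-factor as the sum of two copies of $(\psi\chi)_\fp$. All large $n$ are admissible by \cite[Proposition 3.8]{JL}. If $p$ does not divide the level of $f$, then every $n>a$ is admissible.

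For admissible $n$, we have
\[L(f/K,\psi\chi,z+\tfrac12)=\sum_{\fb}c_f(\fb)\chi(\fb)\Nm\fb^{-z}.\]
Here and below, $\fb$ runs over the integral ideals prime to $\fp$. The $c_f(\fb)$ are the coefficients of $\pi$, and $c_f(\fb)\ll\Nm\fb^\eps$ uniformly in $f$.

\begin{lem}\label{root}
Let $n$ be admissible. The conductor of $L(f/K,\psi\chi,z)$, as an $L$-function of degree four over $\BQ$, is $Q_0q^2$ with $Q_0$ independent of $n$ and $\chi$. Its root number is
\[\epsilon(\chi)=\epsilon_0\,\chi(g)\,\frac1q\Big(\sum_{u\in(\BZ/q\BZ)^\times}\psi\chi(r(u))^{-1}e^{2\pi iu/q}\Big)^2,\]
where $|\epsilon_0|=1$, $g\in\Gamma_n$, and neither depends on $\chi$.

If $f$ has prime level $N\neq p$, and $N$ is unramified in $F_0/\BQ$, then $Q_0\asymp N^2$. In this case $Q_0$ and $\epsilon(\chi)$ are the same for all $f$ of level $N$.
\end{lem}

\begin{proof}
At a finite place other than $\fp$, the character $\chi$ is unramified. Twisting by it does not change the conductor, and multiplies the local root number by the value of $\chi$ at a fixed power of a uniformizer. At $\fp$, the local root number is the square of that of $(\psi\chi)_\fp$. The latter is the normalized Gauss sum times $(\psi\chi)_\fp(q)$. This proves the first part.

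In the second part, only the places above $N$ could depend on $f$. The component of $f$ at $N$ is the twist of the Steinberg representation by an unramified character of order at most two. If $N$ is inert in $K$, this character becomes trivial after base change. If $N$ splits, its sign occurs at both places and cancels. In either case these places contribute $N^2$ to the conductor.
\end{proof}

\subsection{Averages over Characters}
Let $n\geq s$ be admissible, and fix a faithful character $\chi_0$ of $\Gamma_n$. We write $\BE$ for the average over the characters $\chi=\chi_0^b$ with $b\equiv1\bmod p^s$. For $h\in\Gamma_n$,
\begin{equation}\label{orth}
\BE\,\chi(h)=\begin{cases}\chi_0(h)&\text{if }h^{p^s}=1,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lem}\label{kloost}
We have $\BE\big(\epsilon(\chi)\overline{\chi}(\fb)\big)\ll_s q^{-1/2}$, uniformly in $\fb$ and $f$.
\end{lem}

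\begin{proof}
The square of the Gauss sum in Lemma \ref{root} equals
\[\sum_{u\in(\BZ/q\BZ)^\times}\psi\chi(r(u))^{-1}S(1,u;q),\]
where $S(1,u;q)$ is the Kloosterman sum. By \eqref{orth} and Lemma \ref{count}(3), only $O(1)$ classes $u$ survive the average. Since $q$ is a prime power, $S(1,u;q)\ll q^{1/2}$.
\end{proof}

Define
\[V(y)=\frac1{2\pi i}\int_{(2)}\Gamma(1+z)^2(4\pi^2y)^{-z}\frac{dz}z=4\pi\sqrt y\,\mathrm{K}_1(4\pi\sqrt y),\]
where $\mathrm{K}_1$ is the Bessel function. Then $V$ is positive and decreasing, $V(y)=1+O(y^{1/2})$, and $V$ decays faster than any power of $y$. For $YY'=Q_0q^2$, the approximate functional equation \cite[Theorem 5.3]{IK} reads
\begin{equation}\label{afe}
\begin{aligned}
L(f/K,\psi\chi,1)={}&\sum_\fb\frac{c_f(\fb)\chi(\fb)}{\Nm\fb^{1/2}}V\Big(\frac{\Nm\fb}Y\Big)\\
&+\epsilon(\chi)\sum_\fb\frac{\overline{c_f(\fb)\chi(\fb)}}{\Nm\fb^{1/2}}V\Big(\frac{\Nm\fb}{Y'}\Big).
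\end{aligned}
\end{equation}
By \eqref{orth}, the average restricts the first sum to $\fb\in\CK_n$. A dyadic decomposition and Lemma \ref{count} give, for $Y\geq1$,
\begin{align}
\sum_{\fb\in\CK_n,\ \fb\neq\CO_K}\Nm\fb^{-1/2+\eps}V(\Nm\fb/Y)&\ll q^{-\delta/3}+Y^{1/2+\eps}/q,\label{sum1}\\
\sum_{\fb\in\CK_n}\Nm\fb^{\eps}V(\Nm\fb/Y)&\ll Y^\eps(1+Y/q).\label{sum2}
\end{align}

\subsection{A Fixed Newform}
The next proposition is a form of the theorems of \cite{KS, xu}. We include the proof because we need an arbitrary level, an arbitrary $\psi$, and the prime $2$.

\begin{prop}\label{fixed}
Let $f$ be a newform without complex multiplication. For all large $n$ and all faithful characters $\chi$ of $\Gamma_n$, we have $L(f/K,\psi\chi,1)\neq0$.
\end{prop}

\begin{proof}
Choose $s$ such that the field generated by the $a_m(f)$ and the values of $\psi$ meets $\BQ(\mu_{p^\infty})$ inside $\BQ(\mu_{p^s})$. By Shimura's theorem, if the central value vanishes for $\chi_0$, then it vanishes for every character in the average $\BE$.

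Take $Y=q^{3/2}$ in \eqref{afe}. By \eqref{sum1}, the first sum has average $1+O(q^{-\delta/3}+q^{-1/4+2\eps})$. By Lemma \ref{kloost}, the second term has average $O(q^{-1/2}Y'^{\,1/2+\eps})=O_f(q^{-1/4+\eps})$. Hence the average of the central values tends to $1$, uniformly in $\chi_0$.
\end{proof}

\subsection{Newforms of Prime Level}

\begin{thm}\label{uniform}
There are effective constants $n_0$ and $N_0$, depending only on $F$, with the following property. For every prime $N>N_0$, every $n>n_0$ and every character $\psi$ of $\Delta$, there exist a newform $f$ of level $N$ and a faithful character $\chi$ of $\Gamma_n$ such that $L(f/K,\psi\chi,1)\neq0$.
\end{thm}

\begin{proof}
We take $s=1$, and assume that $N\neq p$ is unramified in $F_0/\BQ$. The newforms of level $N$ form an orthogonal basis of $S_2(\Gamma_0(N))$, and none has complex multiplication. Let $\omega_f=(4\pi\langle f,f\rangle)^{-1}$, where $\langle f,f\rangle$ is the Petersson norm on $X_0(N)$. We will prove that
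\begin{equation}\label{moment}
\sum_f\omega_f\,\BE\,L(f/K,\psi\chi,1)=1+O(q^{-\delta'}+N^{-1/10})
\end{equation}
for some $\delta'>0$. This implies the theorem.

The Petersson formula \cite[Chapter 14]{IK}, Weil's bound for Kloosterman sums and the inequality $|\mathrm{J}_1(y)|\leq y/2$ give
\[\sum_f\omega_f\lambda_f(m)=\mathbf 1_{m=1}+O(m^{1/2}N^{-3/2}).\]
In particular $\sum_f\omega_f\ll1$. Comparing Euler factors, we have
\[c_f(\fb)=\psi(\fb)\sum_{k\fa=\fb,\ N\nmid k}\epsilon_K(k)\lambda_f(\Nm\fa),\]
where $k$ is a positive integer, $\fa$ is an integral ideal, and $\psi(\fb)=0$ if $\fb$ is not prime to the conductor of $\psi$. Therefore
\[\sum_f\omega_fc_f(\fb)=D(\fb)+R(\fb).\]
Here $D(\fb)=\epsilon_K(k)\psi((k))$ if $\fb=(k)$ with $k\geq1$ and $N\nmid k$, and $D(\fb)=0$ otherwise. The remainder satisfies
\begin{equation}\label{rem}
R(\fb)\ll\Nm\fb^\eps\min\big(1,\ \Nm\fb^{1/2}N^{-3/2}\big).
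\end{equation}
By Lemma \ref{root}, we may sum \eqref{afe} over $f$ with the same $Y$, $Y'$ and $\epsilon(\chi)$ for all $f$. We will choose $Y\geq q$ and $Y'\gg1$.

\emph{The contribution of $D$.} The map $k\mapsto\epsilon_K(k)\psi\chi((k))$ is a Dirichlet character of modulus $O(q)$. It is nontrivial, being wildly ramified at $p$. Its partial sums are $O(q)$, and this remains true when the multiples of $N$ are omitted. Since $V$ is decreasing, partial summation shows that the terms with $k>q^2$ contribute $O(1/q)$ to each sum in \eqref{afe}, for each $\chi$.

We now average the terms with $k\leq q^2$. By parts (2) and (3) of Lemma \ref{count}, those of the first sum give
\[V(1/Y)+O\big(q^{-\delta/2}+q^{-1}\log q\big).\]
By Lemma \ref{kloost}, those of the second sum give $O(q^{-1/2}\log q)$. So the contribution of $D$ is $1+O(q^{-\delta'})$.

\emph{The contribution of $R$.} Let $R_1$ and $R_2$ be the averaged contributions to the two terms of \eqref{afe}. By \eqref{rem}, \eqref{sum1}, \eqref{sum2} and Lemma \ref{kloost},
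\begin{align*}
R_1&\ll\min\big(N^{-3/2}+q^{-\delta/3}+Y^{1/2+\eps}/q,\ \ N^{-3/2}Y^\eps(1+Y/q)\big),\\
R_2&\ll q^{-1/2}N^{-3/2}Y'^{\,1+\eps}.
\end{align*}
Recall that $YY'\asymp N^2q^2$.

If $q\geq N^{5/4}$, take $Y=q^{39/20}$, so that $Y'\asymp N^2q^{1/20}$. Then
\begin{align*}
R_1&\ll N^{-3/2}+q^{-\delta/3}+q^{-1/40+2\eps},\\
R_2&\ll N^{1/2}q^{-9/20+2\eps}\leq q^{-1/20+2\eps}.
\end{align*}
If $q<N^{5/4}$, take $Y=qN^{5/4}$, so that $Y'\asymp qN^{3/4}$. Then
\[R_1\ll N^{-1/4+3\eps},\qquad R_2\ll q^{1/2}N^{-3/4+2\eps}\leq N^{-1/8+2\eps}.\]
In both cases \eqref{moment} follows on taking $\eps=1/100$.
\end{proof}

\section{$p$-Adic Logarithms under Specializations}\label{sec4}

In this section, $N\neq p$ is a prime, $J=J_0(N)$, and $n>a$. As before, $\sigma$ generates $\Gal(F_n/F_{n-1})$.

\subsection{Specializations of Power Series}
Consider the semi-local algebra
\[S=F_n\otimes_KK_\fp=\prod_{w\mid\fp}F_{n,w}.\]
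By the normal basis theorem, $S$ is free of rank one over $\BQ_p[G_n]$. For $y=(y_w)\in S$, put $v(y)=\min_wv(y_w)$. This function is invariant under $G_n$. For a character $\theta$ of $G_n$, let $e_\theta$ be the corresponding idempotent, acting on $S\otimes_{\BQ_p}\Qb_p$.

Let $z\in S$ satisfy $v(z)>0$ and $\sigma z\neq z$. Define
\[\delta_m=\frac{\sigma z^m-z^m}m\in(\sigma-1)S.\]
These elements tend to $0$ as $m\to\infty$.

\begin{lem}\label{strict}
For every $m\geq2$, we have $v(\delta_m)>v(\delta_1)$.
\end{lem}

\begin{proof}
Since $\sigma z=z+\delta_1$, the binomial theorem gives
\[\delta_m=\sum_{i=1}^m\binom{m-1}{i-1}z^{m-i}\,\frac{\delta_1^i}i.\]
The term with $i=1$ has valuation at least $v(z)+v(\delta_1)$. For $i\geq2$, we have $v(i)\leq(i-1)/(p-1)$, and this is less than $(i-1)v(\delta_1)$ by Lemma \ref{ram}. Hence $v(\delta_1^i/i)>v(\delta_1)$.
\end{proof}

\begin{prop}\label{special}
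There is a character $\psi$ of $\Delta$ with the following property. Let $(a_m)_{m\geq1}$ be any sequence of integers in a finite extension of $\BQ_p$ with $a_1=1$. Then, for every faithful character $\chi$ of $\Gamma_n$,
\[e_{\psi\chi}\Big(\sum_{m\geq1}\delta_m\otimes a_m\Big)\neq0.\]
\end{prop}

\begin{proof}
Let $\CO$ be generated over $\BZ_p$ by the roots of unity of order dividing $\#\Delta$. By (a), it is unramified over $\BZ_p$, and the idempotents $e_\psi$ lie in $\CO[\Delta]$. Put
\[\Lambda=\{y\in S:v(y)>v(\delta_1)\}\otimes_{\BZ_p}\CO.\]
This is an $\CO[G_n]$-submodule of $S\otimes_{\BZ_p}\CO$. It does not contain $\delta_1$, and it contains $\delta_m$ for $m\geq2$ by Lemma \ref{strict}. Since $\delta_1=\sum_\psi e_\psi\delta_1$, we can choose $\psi$ with $e_\psi\delta_1\notin\Lambda$.

Consider the ring
\[\CO'=\CO[\Gamma_n]/(1+\sigma+\dots+\sigma^{p-1})\simeq\CO[\mu_{p^n}].\]
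It is a discrete valuation ring, because $\CO$ is unramified. Let $\fm$ be its maximal ideal. The space $M=e_\psi(\sigma-1)(S\otimes\CO)$ has dimension one over the fraction field of $\CO'$, and $e_\psi\delta_1$ is a basis. The $\CO'$-submodule $M\cap\Lambda$ does not contain this basis vector, so it is contained in $\fm\,e_\psi\delta_1$. Hence
\[e_\psi\delta_m=b_m\,e_\psi\delta_1\quad\text{with }b_m\in\fm\qquad(m\geq2),\]
and $b_m$ tends to $0$.

A faithful character $\chi$ defines a continuous embedding of $\CO'$ in $\Qb_p$. Thus $v(\chi(b_m))>0$ for $m\geq2$, and $e_{\psi\chi}\delta_1\neq0$. It follows that
\[e_{\psi\chi}\Big(\sum_{m\geq1}\delta_m\otimes a_m\Big)=\Big(1+\sum_{m\geq2}a_m\chi(b_m)\Big)e_{\psi\chi}\delta_1,\]
and the factor in parentheses is a unit.
\end{proof}

\subsection{Points near the Cusp}
The $p$-adic logarithm
\[\log:J(S)=\prod_{w\mid\fp}J(F_{n,w})\longrightarrow S\otimes_\BQ\mathrm{Lie}(J)\]
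commutes with $G_n$ and with the Hecke operators. For a newform $f$ of level $N$, pairing with the differential $f\,dt/t$ gives a $\Qb[G_n]$-linear map
\[\Log_f:J(F_n)\otimes\Qb\longrightarrow S\otimes_{\BQ_p}\Qb_p.\]
It satisfies $\Log_f\circ T_m=a_m(f)\Log_f$. So it factors through the projection to the $f$-eigenspace, which is the same for $J$ and for $A_f$.

\begin{thm}\label{all}
Let $x\in X_0(N)(F_n)$ specialize to $\infty$ at every place above $\fp$, and assume that $x\notin X_0(N)(F_{n-1})$. Then there is a character $\psi$ of $\Delta$ such that
\[(A_f(F_n)\otimes\Qb)^{f,\psi\chi}\neq0\]
for every newform $f$ of level $N$ and every faithful character $\chi$ of $\Gamma_n$.
\end{thm}

\begin{proof}
The curve $X_0(N)$ is smooth over $\BZ_p$, and $t$ is a formal parameter along the section $\infty$. Hence $x$ has a parameter $z=t(x)\in S$ with $v(z)>0$. The parameter of $\sigma x$ is $\sigma z$, and $\sigma z\neq z$ because $\sigma x\neq x$.

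At each $w\mid\fp$, the class of $x-\infty$ lies in the formal group of $J$. There the logarithm is computed by integrating invariant differentials formally. Pulling back to the curve, we get $\Log_f(x-\infty)=\sum_m(z^m/m)\otimes a_m(f)$. Therefore
\[\Log_f(\sigma x-x)=\sum_{m\geq1}\delta_m\otimes a_m(f).\]
Let $\psi$ be given by Proposition \ref{special}. Then $e_{\psi\chi}\Log_f(\sigma x-x)\neq0$ for all $f$ and $\chi$, so the $(f,\psi\chi)$-component of $\sigma x-x$ is nonzero.
\end{proof}

\subsection{Proof of Theorem \ref{descent}}
Take $n_0$ and $N_0$ as in Theorem \ref{uniform}, enlarged so that $n_0\geq a+1$ and $N_0\geq p$. Let $n$ be minimal with $x\in X_0(N)(F_n)$, and suppose that $n>n_0$. Let $\psi$ be the character given by Theorem \ref{all}. By Theorem \ref{uniform}, we have $L(f/K,\psi\chi,1)\neq0$ for some newform $f$ of level $N$ and some faithful $\chi$.

The character $\psi\chi$ is at most tamely ramified at $\overline{\fp}$, and it has order $p^{n-a}\geq4$ on the wild inertia group at $\fp$. Theorem \ref{rank0} gives $(A_f(F_n)\otimes\Qb)^{f,\psi\chi}=0$. This contradicts Theorem \ref{all}. \qed

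\section{Torsion Points}\label{sec5}

We fix $d\geq1$. In the first three subsections, $E$ is an elliptic curve over $F$, and $P$ is a torsion point of $E$ with $[F(P):F]\leq d$.

\subsection{Rational Cyclic Subgroups}
Let $\varphi$ be Euler's function.

\begin{lem}\label{cyclic}
Suppose that $P$ has order $\ell^k$, where $\ell$ is a prime. There is an integer $i\leq k$ with $\varphi(\ell^i)\leq d!\,[F_0:\BQ]$ such that the subgroup generated by $\ell^iP$ is defined over $F$.
\end{lem}

\begin{proof}
The conjugates of $P$ over $F$ generate a subgroup $H\simeq\BZ/\ell^k\BZ\times\BZ/\ell^i\BZ$ with $i\leq k$. The group $\ell^iH$ is defined over $F$, and is generated by $\ell^iP$. The field $F(H)$ has degree at most $d!$ over $F$, and contains $\mu_{\ell^i}$ by the Weil pairing. Choose a prime of $K$ above $\ell$ different from $\fp$. It is unramified in $K_\infty$, so the places of $F(H)$ above it have absolute ramification index at most $d!\,[F_0:\BQ]$. This index is at least $\varphi(\ell^i)$.
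\end{proof}

\subsection{Points of Large Prime Order}

\begin{prop}\label{primes}
There is an effective constant $N_1$, depending only on $F$ and $d$, such that $P$ cannot have prime order $N>N_1$.
\end{prop}

\begin{proof}
Suppose that $P$ has large prime order $N$. By Lemma \ref{cyclic}, the subgroup $C$ generated by $P$ is defined over $F$. So we have a point
\[x=(E/C,\,E[N]/C)\in X_0(N)(F).\]

Choose a number field inside $F(P)$, containing $K$, over which $E$ and $P$ are defined, and let $w$ be any of its places above $\fp$. The residue field at $w$ has at most $u=p^{d[F_a:K]}$ elements. Assume that $N>(\sqrt u+1)^2$. The point $P$ keeps its order in the special fibre of the N\'eron model, whose identity component has fewer than $N$ rational points. So $P$ gives a rational point of order $N>4$ in the component group. Thus $E$ has split multiplicative reduction at $w$, and $C\neq\mu_N$ under the Tate uniformization. The curve $E/C$ is then a Tate curve in which $E[N]/C$ is $\mu_N$. In other words, $x$ specializes to $\infty$ at $w$. This holds for every such number field and every $w$, so Theorem \ref{descent} gives $x\in X_0(N)(F_{n_0})$.

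Let $y=(E,P)\in X_1(N)(\Qb)$. Its image in $X_0(N)$ is the image of $x$ under the Atkin--Lehner involution, and so is defined over $F_{n_0}$. Let $I\subset G_{F_{n_0}}$ be the inertia group of a place of $\Qb$ above $\fp$. For $\tau\in I$, we have $\tau y=\langle b\rangle y$ for some diamond operator $\langle b\rangle$. The points $y$ and $\tau y$ have the same reduction, which is a cusp. The group $(\BZ/N\BZ)^\times/\{\pm1\}$ acts freely on the cusps of $X_1(N)$ in characteristic $p$. Hence $\tau y=y$.

Since $n_0\geq a$, the group $I$ maps onto $\Gal(F/F_{n_0})$. So $G_{F_{n_0}}=G_F\cdot I$, and $y$ has degree at most $d$ over $F_{n_0}$. Thus $y$ is a non-cuspidal point of $X_1(N)$ of degree at most $d\,[F_{n_0}:\BQ]$. Merel's theorem \cite{merel96} now bounds $N$ effectively.
\end{proof}

\subsection{Points of Prime Power Order}

\begin{lem}\label{finite}
For each prime $\ell$, the set $X_0(\ell^k)(F)$ is finite for all large $k$.
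\end{lem}

\begin{proof}
A newform with complex multiplication and of level dividing $\ell^k$ comes from a Hecke character of an imaginary quadratic field ramified only at $\ell$. There are at most two such fields. For a given field, two such characters of the same infinity type differ by a ring class character of conductor dividing $\ell^{\lceil k/2\rceil}$. So there are $O_\ell(\ell^{k/2})$ such newforms. Each contributes at most $k+1$ to the genus of $X_0(\ell^k)$, which is $\gg\ell^k$ for large $k$. Hence, for large $k$, the Jacobian $J_0(\ell^k)$ has a quotient $A$ of dimension at least $2$ that is isogenous to a product of varieties $A_f$ with $f$ without complex multiplication.

Apply Proposition \ref{fixed} and Theorem \ref{rank0} to all conjugates of these forms and to all characters of $\Delta$. We obtain $A(F)\otimes\BQ=A(F_m)\otimes\BQ$ for some $m$, so $A(F)$ has finite rank. The image of $X_0(\ell^k)$ in $A$, with $\infty$ sent to $0$, is a curve that generates $A$. It is therefore not a translate of an abelian subvariety. By the Mordell--Lang theorem for groups of finite rank \cite{faltings, mcquillan}, it meets $A(F)$ in a finite set.
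\end{proof}

\begin{prop}\label{powers}
Let $\ell$ be a prime. If $\ell=p$, assume that $E$ does not have complex multiplication by an order of $K$. If $P$ has order $\ell^k$, then $k$ is bounded in terms of $\ell$, $F$ and $d$.
\end{prop}

\begin{proof}
By Lemmas \ref{cyclic} and \ref{finite}, either $k$ is bounded or $j(E)$ lies in a finite set depending only on $\ell$ and $F$. So we may fix $j(E)$, and a curve $E_0$ with this invariant over some $F_m$. The curves $E$ and $E_0$ become isomorphic over an extension of $F$ of degree at most $6$. Thus $E_0$ has a point of order $\ell^k$ whose $G_F$-orbit has at most $6d$ elements. It suffices to show that the smallest size of such an orbit tends to infinity with $k$.

Suppose that $E_0$ has no complex multiplication. The image of $G_{F_m}$ in $\mathrm{GL}_2(\BZ_\ell)$ is open by Serre \cite{serre72}. As $F/F_m$ is abelian, the image of $G_F$ contains an open subgroup of $\SL_2(\BZ_\ell)$, and the claim follows.

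Suppose that $E_0$ has complex multiplication by an order of $K'$. Every prime $\fl$ of $K'$ above $\ell$ lies below a prime of $F_mK'$ not dividing $\fp$. This is clear if $\ell\neq p$. If $\ell=p$, it holds because $K'\neq K$, so that $\Gal(KK'/K)$ permutes transitively the primes of $K'$ above $p$. The inertia group of such a prime of $F_mK'$ is contained in $G_F$. By the theory of complex multiplication \cite{ST}, its image on the Tate module contains an open subgroup of $\CO_{K',\fl}^\times$. Hence the image of $G_F$ contains an open subgroup of $(\CO_{K'}\otimes\BZ_\ell)^\times$, and in particular an open group of scalars. The claim follows again.
\end{proof}

\subsection{Proof of the Main Theorem}
Let $E/L$ be as in Theorem \ref{main}. Choose an elliptic curve $E'/F$ with $j(E')=j(E)$. The two curves are isomorphic over an extension of $L$ of degree at most $6$. So each point of $E(L)_\tor$ gives a point of $E'$ of the same order and of degree at most $6d$ over $F$.

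We apply the preceding results with $6d$ in place of $d$. By Proposition \ref{primes}, the order of such a point has no prime factor greater than $N_1$. By Proposition \ref{powers}, its $\ell$-part is bounded for each $\ell\leq N_1$, unless $\ell=p$ and $E$ has complex multiplication by an order of $K$. Thus the groups in (i) and (ii) are killed by an integer $e$ depending only on $F$ and $d$, and we may take $B=e^2$. \qed

\section{Appendix A: Twists with Nonzero Central Value}

Let $f$ be a newform, and let $\rho$ be an odd irreducible two-dimensional Artin representation of $G_\BQ$. Let $\lambda$ be a prime of a common field of coefficients, lying above a prime $\ell\geq5$ that divides neither the level of $f$ nor the conductor of $\rho$. Let $\rho_f$ be the $\lambda$-adic representation of $f$ occurring in the Tate module of $A_f$. Let $T$ be the tensor product of stable lattices in $\rho_f$ and $\rho$, and put $H=G_{\BQ(\mu_{\ell^\infty})}$. We use the following case, in weights $2$ and $1$, of the theorem of Kings, Loeffler and Zerbes \cite[\S\S11.1 and 11.7]{KLZ}. For Mordell--Weil groups of elliptic curves, see also \cite{BDR}.

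\begin{thm}\label{klz}
Assume that
\begin{enumerate}
\item[(1)] $f$ is ordinary at $\lambda$, and the eigenvalues of $\rho(\mathrm{Frob}_\ell)$ are distinct modulo $\lambda$;
\item[(2)] $T/\lambda T$ is absolutely irreducible as a representation of $H$;
\item[(3)] $T/(\tau-1)T$ is free of rank one for some $\tau\in H$;
\item[(4)] some element of $H$ acts on $T$ as $-1$.
\end{enumerate}
If $L(f\otimes\rho,1)\neq0$, then the Bloch--Kato Selmer group of $T\otimes\BQ_\ell$ over $\BQ$ is zero.
\end{thm}

\begin{proof}[Proof of Theorem \ref{rank0}]
Let $\rho=\mathrm{Ind}_K^\BQ\theta^{-1}$, so that $L(f\otimes\rho,1)\neq0$. Let $\mathcal E$ be the Galois closure of the field generated by the $a_m(f)$ and the values of $\theta$. The $(f,\theta)$-eigenspace is defined over $\mathcal E$. By the Kummer map and Shapiro's lemma, its completion at any prime $\lambda$ of $\mathcal E$ embeds in the Selmer group above. So it is enough to find one $\lambda$ satisfying (1)--(4).

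By hypothesis, some element $\tau_0$ of the wild inertia group at $\fp$ has $\rho(\tau_0)=\mathrm{diag}(\alpha,1)$ with $\alpha^2\neq1$. Hence $\rho$ is irreducible. Its projective image is dihedral of order at least $6$, and complex conjugation is not central in it. On the other hand, the $a_m(f)$ are totally real, so complex conjugation is central in $\Gal(\mathcal E/\BQ)$. It follows that $\rho(G_{\mathcal E})$ contains a non-scalar matrix.

By the Chebotarev density theorem, a set of primes $\ell$ of positive density split completely in $\mathcal E$ and have $\rho(\mathrm{Frob}_\ell)$ non-scalar. The primes with $a_\ell(f)=0$ have density zero \cite{serre81}. We choose $\ell$ in this set, large, different from $p$, prime to the order of the image of $\rho$, and with $a_\ell(f)\neq0$. All conjugates of $a_\ell(f)$ have absolute value at most $2\sqrt\ell<\ell$, so some $\lambda\mid\ell$ does not divide $a_\ell(f)$. Then (1) holds, and the coefficient ring is $\BZ_\ell$.

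Since $\ell$ is large, the image of $\rho_f$ contains $\SL_2(\BZ_\ell)$ by Ribet \cite{ribet85}. This group is perfect, while $H\cap\ker\rho$ is normal in $G_\BQ$ with solvable quotient. Hence
\[\rho_f(H\cap\ker\rho)=\SL_2(\BZ_\ell)=\rho_f(H).\]
This gives (4). As $\rho$ is unramified at $\ell$, we have $\rho(H)=\rho(G_\BQ)$, and (2) follows. Finally $\tau_0\in H$. Multiplying it by an element of $H\cap\ker\rho$, we find $\tau\in H$ with
\[\rho_f(\tau)=\mathrm{diag}(\alpha^{-1},\alpha),\qquad\rho(\tau)=\mathrm{diag}(\alpha,1).\]
The eigenvalues of $\tau$ on $T$ are $1,\alpha^{-1},\alpha^2,\alpha$. The last three are not $1$ modulo $\lambda$, because $\alpha$ has order prime to $\ell$. This gives (3).
\end{proof}

\section{Appendix B: A Curve with Infinite Torsion}

Take $K=\BQ(i)$ and $p=5$, and let $E_0$ be the curve $y^2=x^3-x$ over $K$. The group $G_K$ acts on $E_0[\fp^\infty]\simeq\BQ_5/\BZ_5$ through a character
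\[\kappa:G_K\longrightarrow\BZ_5^\times=\mu_4\times(1+5\BZ_5).\]
Since $\mathrm{Aut}(E_0)=\mu_4$, there is a quartic twist $E$ of $E_0$ over $K$ for which the corresponding character takes values in $1+5\BZ_5$. At every prime other than $\fp$, the inertia group has finite image under this character \cite{ST}, and hence trivial image. So the character factors through $\Gal(K_\infty/K)$, and
\[E[\fp^\infty]\subset E(K_\infty).\]
Thus the exception in Theorem \ref{main}(ii) cannot be removed.

\begin{thebibliography}{99}

\bibitem{BDR} M. Bertolini, H. Darmon and V. Rotger, \emph{Beilinson--Flach elements and Euler systems II: the Birch and Swinnerton-Dyer conjecture for Hasse--Weil--Artin $L$-series}, J. Algebraic Geom. 24 (2015).

\bibitem{CDKN} M. Chou, H. Daniels, I. Krijan and F. Najman, \emph{Torsion groups of elliptic curves over the $\BZ_p$-extensions of $\BQ$}, New York J. Math. 27 (2021).

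\bibitem{CW} J. Coates and A. Wiles, \emph{On the conjecture of Birch and Swinnerton-Dyer}, Invent. Math. 39 (1977).

\bibitem{coleman} R. Coleman, \emph{Effective Chabauty}, Duke Math. J. 52 (1985).

\bibitem{duke} W. Duke, \emph{The critical order of vanishing of automorphic $L$-functions with large level}, Invent. Math. 119 (1995).

\bibitem{ellenberg} J. Ellenberg, \emph{Galois representations attached to $\BQ$-curves and the generalized Fermat equation $A^4+B^2=C^p$}, Amer. J. Math. 126 (2004).

\bibitem{faltings} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem{imai} H. Imai, \emph{A remark on the rational points of abelian varieties with values in cyclotomic $\BZ_p$-extensions}, Proc. Japan Acad. 51 (1975).

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

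\bibitem{JL} H. Jacquet and R. Langlands, \emph{Automorphic Forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, 1970.

\bibitem{kamienny} S. Kamienny, \emph{Torsion points on elliptic curves and $q$-coefficients of modular forms}, Invent. Math. 109 (1992).

\bibitem{KLZ} G. Kings, D. Loeffler and S. Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. 5 (2017).

\bibitem{KS} J. Kwon and H.-S. Sun, \emph{Non-vanishing of special $L$-values of cusp forms on $\mathrm{GL}(2)$ with totally split prime power twists}, available on arXiv.

\bibitem{li} H. Li, \emph{Torsion groups of rational elliptic curves over $\BZ_p$-extensions of quadratic fields: the $p\leq5$ case}, arXiv:2607.13514.

\bibitem{LR} W. Luo and D. Ramakrishnan, \emph{Determination of modular forms by twists of critical $L$-values}, Invent. Math. 130 (1997).

\bibitem{mazur72} B. Mazur, \emph{Rational points of abelian varieties with values in towers of number fields}, Invent. Math. 18 (1972).

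\bibitem{mazur77} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).

\bibitem{mazur78} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978).

\bibitem{mcquillan} M. McQuillan, \emph{Division points on semi-abelian varieties}, Invent. Math. 120 (1995).

\bibitem{merel96} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996).

\bibitem{merel01} L. Merel, \emph{Sur la nature non-cyclotomique des points d'ordre premier des courbes elliptiques}, with an appendix by E. Kowalski and P. Michel, Duke Math. J. 110 (2001).

\bibitem{ribet81} K. Ribet, \emph{Torsion points of abelian varieties in cyclotomic extensions}, appendix to a paper of N. Katz and S. Lang, Enseign. Math. 27 (1981).

\bibitem{ribet85} K. Ribet, \emph{On $l$-adic representations attached to modular forms II}, Glasgow Math. J. 27 (1985).

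\bibitem{rohrlich} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984).

\bibitem{serre72} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).

\bibitem{serre81} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981).

\bibitem{ST} J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. 88 (1968).

\bibitem{shimura} G. Shimura, \emph{The special values of the zeta functions associated with cusp forms}, Comm. Pure Appl. Math. 29 (1976).

\bibitem{xu} R. Xu, \emph{Nonvanishing of special $L$-values of cusp forms on $\mathrm{GL}(2)$ with totally split prime power twists: without the class number hypothesis}, arXiv:2610.03976.

\bibitem{XY} S. Xu and H. Yuan, \emph{Torsion growth of rational elliptic curves over $\BZ_p$-extensions of quadratic fields}, arXiv:2607.17303.

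\bibitem{yap} J. W. Yap, \emph{A new proof of Merel's uniform boundedness theorem}, arXiv:2611.39721.

\end{thebibliography}

\end{document}
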